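\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}

\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\claim}[1]{\medskip\noindent\emph{#1}\par}

\title{Beyond potential maximal cliques: 3-coloring circle graphs,\\ and independent sets with no large theta or pyramid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give polynomial-time algorithms for two problems that the theory of minimal separators and potential maximal cliques does not reach. First, we show that list 3-coloring is solvable in polynomial time in circle graphs, and more generally in interval filament graphs given with a model. For circle graphs this was open even without lists, and only a quasipolynomial algorithm was known. As a consequence, one can decide in polynomial time whether a graph has a three-page book embedding with a prescribed vertex order. Second, we show that for every fixed $k$, the maximum weight independent set problem is solvable in polynomial time in graphs with no $k$-theta and no $k$-pyramid as an induced minor. These graphs may have exponentially many minimal separators, and the theorem is a common generalization of the results for $P_5$-free graphs, $K_{2,t}$-induced-minor-free graphs, and (theta, pyramid, prism, turtle)-free graphs.
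\end{abstract}

\section{Introduction}\label{sec:intro}

Graphs are finite and simple, and $n$ denotes the number of vertices. A set $S\subseteq V(G)$ is a \emph{minimal separator} of $G$ if two components of $G\setminus S$ have neighborhood exactly $S$. A class of graphs is \emph{tame} if the number of minimal separators of its members is bounded by a polynomial in $n$.

Tame classes matter because of the method of potential maximal cliques, due to Bouchitt\'e and Todinca \cite{BT1,BT2}. In every tame class, this method finds in polynomial time a maximum-weight induced subgraph of treewidth less than a given constant \cite{FTV}. In particular, it solves the \textsc{maximum weight independent set} problem (\textsc{MWIS}). This motivated the theorem of Abrishami, Chudnovsky, Dibek, Thomass\'e, Trotignon and Vu\v{s}kovi\'c \cite{ACDTTV} that (theta, pyramid, prism, turtle)-free graphs form a tame class. The method has two limits: the solution must have bounded treewidth, and the graph must have few minimal separators. We prove one theorem beyond each limit.

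We begin with the first limit. In \textsc{list 3-coloring}, every vertex $v$ has a list $L(v)\subseteq\{1,2,3\}$, and we ask for a proper coloring that gives each vertex a color from its list. Rz\k{a}\.zewski \cite{Rz} solved this problem in time $n^{\Oh(\log^5 n)}$ in every tame class, and asked:

\begin{question}[\cite{Rz}]\label{q:tame}
Does \textsc{list 3-coloring} have a polynomial-time algorithm in every tame class?
\end{question}

The best-known case of Question \ref{q:tame} is much older than the question. A \emph{circle graph} is the intersection graph of a set of chords of a circle, and circle graphs are tame \cite{KKW}. Unger proved that 4-coloring them is NP-complete \cite{Unger88}, and in 1992 he announced a polynomial-time algorithm for 3-coloring them \cite{Unger92}. Bachmann, Rutter and Stumpf \cite{BRS} found errors in that algorithm and concluded that the problem is open. The fastest algorithm so far, by Ajaykrishnan E S, Ganian, Lokshtanov and Surianarayanan \cite{EGLS}, takes time $n^{\Oh(\log n)}$. Our main result settles the problem.

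\begin{theorem}\label{thm:circle}
\textsc{List 3-coloring} can be solved in time $\Oh(n^{14})$ in circle graphs.
\end{theorem}

Given an order of the vertices of a graph, a \emph{three-page book embedding} is a partition of the edges into three sets, none of which contains two edges whose ends alternate in the order. The pairs of alternating edges define a circle graph, so we obtain:

\begin{corollary}
One can decide in polynomial time whether a graph with a given vertex order has a three-page book embedding.
\end{corollary}

The proof needs only the following structure. A \emph{filament model} of $G$ assigns to each vertex $v$ an interval $[\ell(v),r(v)]$, the $2n$ endpoints being $1,\dots,2n$, such that:
\begin{itemize}
\itemsep0em
\item[(F1)] vertices with disjoint intervals are non-adjacent;
\item[(F2)] if $\ell(u)<\ell(v)<r(u)<r(v)$, then $u$ and $v$ are adjacent;
\item[(F3)] if the interval of $u$ contains that of $v$, which contains that of $w$, and $uv,vw\notin E(G)$, then $uw\notin E(G)$.
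\end{itemize}
The interval filament graphs of Gavril \cite{Gavril} have such models, and they include polygon-circle, circular-arc, chordal and cocomparability graphs. A circle graph has a filament model in which vertices with nested intervals are non-adjacent, and it can be found in time $\Oh(n^2)$ \cite{Spinrad}.

\begin{theorem}\label{thm:filament}
Given a graph with a filament model, \textsc{list 3-coloring} can be solved in time $\Oh(n^{17})$.
\end{theorem}

We turn to the second limit. The following graphs from \cite{ACDTTV} have exponentially many minimal separators. Each has vertices $a_1,\dots,a_k,b_1,\dots,b_k$ and edges $a_ib_i$ for $1\le i\le k$.
\begin{itemize}
\itemsep0em
\item The \emph{$k$-theta} has, in addition, a vertex adjacent to every $a_i$ and a vertex adjacent to every $b_i$.
\item The \emph{$k$-pyramid} has, in addition, a vertex adjacent to every $a_i$, and all edges $b_ib_j$.
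\item The \emph{$k$-prism} has, in addition, all edges $a_ia_j$ and all edges $b_ib_j$.
\end{itemize}
A \emph{$k$-creature} in $G$ consists of four disjoint sets $A$, $B$, $X=\{x_1,\dots,x_k\}$ and $Y=\{y_1,\dots,y_k\}$ such that $A$ and $B$ are connected, $X\subseteq N(A)$, $Y\subseteq N(B)$, and the edges between $A\cup X$ and $B\cup Y$ are exactly $x_1y_1,\dots,x_ky_k$.

It was conjectured in \cite{ACDTTV} that graphs with no $k$-creature form a tame class. Gartland and Lokshtanov \cite{GL1} disproved this. Tameness is restored if one also excludes a skinny ladder as an induced minor \cite{GJLNPRS}, and see \cite{GL2} for a quasipolynomial bound under a weaker extra hypothesis. For \textsc{MWIS} no extra hypothesis is needed, and even $k$-prisms may be allowed. We call a $k$-creature \emph{spiny} if $X$ is an independent set, and we let $\G_k$ be the class of graphs with no spiny $k$-creature.

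\begin{theorem}\label{thm:mwis}
For every $k\ge2$, \textsc{MWIS} can be solved in time $n^{\Oh(k^2)}$ in $\G_k$.
\end{theorem}

\begin{corollary}\label{cor:minor}
For every $k$, \textsc{MWIS} can be solved in polynomial time in graphs that have neither the $k$-theta nor the $k$-pyramid as an induced minor.
\end{corollary}

\begin{proof}
Suppose there is a spiny $4^k$-creature, and contract each of $A$ and $B$ to a vertex. By Ramsey's theorem, $Y$ contains an independent set or a clique of size $k$. These give a $k$-theta and a $k$-pyramid, respectively. So the graphs in question belong to $\G_{4^k}$.
\end{proof}

A spiny $2$-creature has $P_5$ as an induced minor, and a spiny $t$-creature has $K_{2,t}$ as an induced minor. Hence Theorem \ref{thm:mwis} implies polynomial-time solvability in $P_5$-free graphs \cite{LVV} and in $K_{2,t}$-induced-minor-free graphs \cite{DMS}. It also covers the class of \cite{ACDTTV}, which has no $3$-creature by \cite[Lemma 4.1]{ACDTTV}. In contrast, \textsc{MWIS} remains NP-hard when certain planar graphs, and even certain trees, are excluded as induced minors \cite{BC,CMPR}. The $k$-theta cannot be dropped from Corollary \ref{cor:minor} unless $\mathrm{P}=\mathrm{NP}$, because no planar graph has the $5$-pyramid as an induced minor.

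We leave three problems open: Question \ref{q:tame} for general tame classes, whether the $k$-pyramid can be dropped from Corollary \ref{cor:minor}, and whether Theorem \ref{thm:mwis} extends to induced subgraphs of bounded treewidth.

Both algorithms are dynamic programs, and in both the difficulty is to keep the description of the boundary of a subproblem from growing with the depth of the recursion. For coloring, branching combined with repeated halving is also the approach of the quasipolynomial algorithms \cite{EGLS,Rz}, and Lemma \ref{lem:halving} is in their spirit. The new point is that each cut can be described without reference to the colors chosen at earlier cuts. For \textsc{MWIS}, we borrow the completion of the neighborhoods of the solution from \cite{LVV}, the use of supersets of separators from \cite{ACPRS}, and the induction on vertices in Lemma \ref{lem:recovery} from \cite{BT2}. The private-neighbor arguments in Lemmas \ref{lem:few} and \ref{lem:clique} are adapted from \cite{GL1,GJLNPRS}.

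In Section \ref{sec:coloring}, we prove Theorems \ref{thm:circle} and \ref{thm:filament}; the later sections do not depend on it. Section \ref{sec:domination} contains domination lemmas for $\G_k$. In Section \ref{sec:structure}, we study the separators that avoid a given independent set, and in Section \ref{sec:algorithm} we deduce Theorem \ref{thm:mwis}.

\subsection*{Definitions}

We identify a set of vertices with the subgraph that it induces. Connected sets are non-empty. For $X\subseteq V(G)$, we write $N(X)$ for the set of vertices outside $X$ with a neighbor in $X$, and $N[X]=X\cup N(X)$. Two sets are \emph{anticomplete} if they are disjoint and no edge joins them, and otherwise they \emph{touch}. A component $D$ of $G\setminus X$ is \emph{full} if $N(D)=X$. A \emph{clique cutset} is a clique, possibly empty, whose deletion leaves at least two components. An \emph{induced minor} is obtained by deleting vertices and contracting edges. We write $X\sd Y$ for the symmetric difference of $X$ and $Y$.

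\section{Coloring graphs with a filament model}\label{sec:coloring}

In this section, $G$ is a graph with a filament model and lists. A coloring of a set of vertices is \emph{valid} if it is proper and respects the lists. For an integer $0\le g\le 2n$, let
\[
S_g=\{v:\ \ell(v)\le g<r(v)\}.
\]
Thus $S_g$ consists of the vertices whose intervals pass over the gap between $g$ and $g+1$, and $S_0=S_{2n}=\emptyset$. For $p\le q$, let $V(p,q)$ be the set of vertices with both endpoints in $\{p+1,\dots,q\}$, and let $W(p,q)$ be the set of vertices with at least one endpoint there. Then $W(p,q)\setminus V(p,q)=S_p\sd S_q$. If $p\le g\le q$, then $S_p\cap S_q\subseteq S_g$ and $S_g\setminus(S_p\cap S_q)\subseteq W(p,q)$. Let $\gamma=\log_2 6<2.6$.

We cannot list the colorings of a prescribed set $S_g$. The first lemma shows that a short list suffices if we are free to choose $g$.

\begin{lemma}\label{lem:halving}
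Let $0\le p\le q\le 2n$. There is a family $\F(p,q)$ of at most $6^{\lceil\log_2(q-p+1)\rceil}$ pairs $(g,\varphi)$, where $p\le g\le q$ and $\varphi$ maps $S_g\setminus(S_p\cap S_q)$ to $\{1,2,3\}$, such that every proper $3$-coloring of $W(p,q)$ extends $\varphi$ for some $(g,\varphi)\in\F(p,q)$.
\end{lemma}

\begin{proof}
If $p=q$, we take the single pair formed by $p$ and the empty map. Otherwise, let $m=\lfloor(p+q)/2\rfloor$, and let
\[
P=(S_p\cap S_m)\setminus S_q,\qquad Q=(S_{m+1}\cap S_q)\setminus S_p .
\]
These are disjoint subsets of $W(p,q)$. For $u\in P$ and $v\in Q$ we have
\[
\ell(u)\le p<\ell(v)\le m+1\le r(u)\le q<r(v).
\]
Since endpoints are distinct, $\ell(v)<r(u)$, and so $u$ and $v$ are adjacent by (F2). Consequently, no color appears on both $P$ and $Q$, and every proper $3$-coloring uses at most one color on $P$ or at most one color on $Q$.

If $p\le g\le m$, then $S_g\setminus(S_p\cap S_q)$ is the disjoint union of $P$ and $S_g\setminus(S_p\cap S_m)$. For each $(g,\varphi)\in\F(p,m)$ and each color $c$, we extend $\varphi$ by giving color $c$ to all of $P$, and we put the resulting pair in $\F(p,q)$. We do the same with $\F(m+1,q)$ and $Q$. Since $W(p,m)$ and $W(m+1,q)$ are subsets of $W(p,q)$, both the required property and the bound on the size follow by induction.
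\end{proof}

\begin{lemma}\label{lem:inside}
Let $q\ge p+2$. There is a family $\E(p,q)$ of $\Oh(n^\gamma)$ pairs $(g,\varphi)$, where $p<g<q$ and $\varphi$ maps $S_g\setminus(S_p\cap S_q)$ to $\{1,2,3\}$, such that every proper $3$-coloring of $W(p,q)$ extends $\varphi$ for some $(g,\varphi)\in\E(p,q)$.
\end{lemma}

\begin{proof}
A vertex $v\in(S_{p+1}\cap S_{q-1})\setminus(S_p\cap S_q)$ has $\ell(v)=p+1$ or $r(v)=q$, so there are at most two such vertices. Extend every member of $\F(p+1,q-1)$ to these vertices in all possible ways.
\end{proof}

All these families can be constructed in total time $\Oh(n^6)$. Note that $\E(p,q)$ depends only on $p$, $q$ and the model.

A \emph{state} is a triple $(p,q,\psi)$, where $p<q$ and $\psi$ is a valid coloring of $(S_p\sd S_q)\cup U$ for some $U\subseteq S_p\cap S_q$ with $|U|\le3$. The state is \emph{feasible} if $\psi$ extends to a valid coloring of $W(p,q)\cup U$. Every state with $q=p+1$ is feasible, because then $V(p,q)=\emptyset$. Our task is to decide whether the \emph{initial state} $(0,2n,\emptyset)$ is feasible.

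Let $q\ge p+2$. A \emph{move} at the state $(p,q,\psi)$ is a pair $(g,\varphi)\in\E(p,q)$ such that $\psi$ and $\varphi$ agree wherever both are defined, and their union $\chi$ is a valid coloring. The domain of $\chi$ contains $S_p\sd S_g$ and $S_g\sd S_q$, and is contained in $S_p\cup S_g\cup S_q$. For $(a,b)\in\{(p,g),(g,q)\}$, we form a set $U_{ab}$ as follows: for each color that $\chi$ uses on $S_a\cap S_b$, take a vertex of that color in $S_a\cap S_b$ whose interval is shortest. Let $\psi_{ab}$ be the restriction of $\chi$ to $(S_a\sd S_b)\cup U_{ab}$. The two states $(a,b,\psi_{ab})$ are the \emph{children} of the move.

\begin{lemma}\label{lem:innermost}
With this notation, if $w\in V(a,b)$ has a neighbor of color $c$ under $\chi$, then it has a neighbor of color $c$ under $\psi_{ab}$.
\end{lemma}

\begin{proof}
Let $u$ be a neighbor of $w$ with $\chi(u)=c$. By (F1) the intervals of $u$ and $w$ meet, and since $u\in S_p\cup S_g\cup S_q$, it follows that $u\in S_a\cup S_b$. We are done if $u\in(S_a\sd S_b)\cup U_{ab}$. Otherwise $u\in S_a\cap S_b$, and $U_{ab}$ contains a vertex $v\ne u$ of color $c$. The vertices $u$ and $v$ are non-adjacent and their intervals meet, so the intervals are nested by (F2). By the choice of $v$, the interval of $u$ contains that of $v$, which contains that of $w$. Since $uw\in E(G)$ and $uv\notin E(G)$, (F3) gives $vw\in E(G)$.
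\end{proof}

\begin{lemma}\label{lem:recurrence}
A state $(p,q,\psi)$ with $q\ge p+2$ is feasible if and only if it has a move whose two children are feasible.
\end{lemma}

\begin{proof}
Suppose that a valid coloring $\theta$ shows that the state is feasible. By Lemma \ref{lem:inside}, $\theta$ extends $\varphi$ for some $(g,\varphi)\in\E(p,q)$. This pair is a move, and restrictions of $\theta$ show that its children are feasible.

Conversely, suppose that both children of a move $(g,\varphi)$ are feasible. Extend $\chi$ to $V(p,g)$ and $V(g,q)$ by the colorings that show this. Every other vertex of $V(p,q)$ is in $S_g\setminus(S_p\cap S_q)$, so it is colored by $\chi$. By (F1), $V(p,g)$ is anticomplete to $V(g,q)$. By Lemma \ref{lem:innermost}, no vertex of these two sets has a neighbor of its own color in the domain of $\chi$. So we have a valid extension of $\psi$ to $V(p,q)$.
\end{proof}

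It remains to count states. A \emph{profile} is a pair that belongs to some family $\E(p,q)$, or one of the pairs $(0,\emptyset)$ and $(2n,\emptyset)$. There are $\Oh(n^{2+\gamma})$ profiles. A state is \emph{reachable} if it is the initial state or a child of a move at a reachable state.

\begin{lemma}\label{lem:count}
For every reachable state $(p,q,\psi)$, there are profiles $(p,\varphi_1)$ and $(q,\varphi_2)$ such that $\varphi_1$ extends the restriction of $\psi$ to $S_p\setminus S_q$, and $\varphi_2$ extends the restriction of $\psi$ to $S_q\setminus S_p$.
\end{lemma}

\begin{proof}
This holds for the initial state. Suppose it holds for $(p,q,\psi)$, and consider the child $(p,g,\psi_{pg})$ of a move $(g,\varphi)$. Since $S_p\setminus S_g\subseteq S_p\setminus S_q$, the map $\psi_{pg}$ agrees with $\varphi_1$ on $S_p\setminus S_g$. Since $S_g\setminus S_p\subseteq S_g\setminus(S_p\cap S_q)$, it agrees with $\varphi$ on $S_g\setminus S_p$. So the profiles $(p,\varphi_1)$ and $(g,\varphi)$ serve for this child. The other child is symmetric.
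\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:circle} and \ref{thm:filament}]
We evaluate the recurrence of Lemma \ref{lem:recurrence} from the initial state, and store the answer for each state that we meet. The recursion ends because $q-p$ decreases. By Lemma \ref{lem:count}, a reachable state is determined by two profiles, the set $U$ and the colors on $U$. Hence there are $\Oh(n^{7+2\gamma})$ reachable states. At each of them we examine $\Oh(n^\gamma)$ pairs, in time $\Oh(n^2)$ each. The total time is $\Oh(n^{9+3\gamma})=\Oh(n^{17})$, and a coloring is recovered from the successful moves.

For a circle graph, we use a model in which vertices with nested intervals are non-adjacent. Then $S_a\cap S_b$ is anticomplete to $V(a,b)$, so Lemma \ref{lem:innermost} holds with $U_{ab}=\emptyset$. With this choice there are $\Oh(n^{4+2\gamma})$ reachable states, and the time is $\Oh(n^{6+3\gamma})=\Oh(n^{14})$.
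\end{proof}

\section{Domination in graphs with no spiny creature}\label{sec:domination}

We first show that a spiny creature can be extracted when its vertices are replaced by connected sets.

\begin{lemma}\label{lem:core}
Let $A,C,D_1,\dots,D_k,E_1,\dots,E_k$ be connected sets in a graph $G$. Suppose that $A$ is anticomplete to $C$, and that for all $i\ne j$:
\begin{enumerate}[(i)]
\itemsep0em
\item $A$ touches $D_i$, $D_i$ touches $E_i$, and $E_i$ touches $C$;
\item $D_i$ is anticomplete to $C\cup D_j\cup E_j$, and $E_i$ is anticomplete to $A$.
\end{enumerate}
Then $G$ has a spiny $k$-creature.
\end{lemma}

\begin{proof}
Let $P_i$ be a shortest path from $A$ to $C$ in $A\cup D_i\cup E_i\cup C$. Its first interior vertex has a neighbor in $A$, so it lies in $D_i$. Its last interior vertex has a neighbor in $C$, so it does not lie in $D_i$. Let $y_i$ be the first interior vertex outside $D_i$, and let $x_i\in D_i$ be its predecessor. Let $A'$ consist of $A$ and the interior vertices before $x_i$ on each $P_i$. Let $B'$ consist of $C$ and the interior vertices after $y_i$ on each $P_i$.

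The interior of $P_i$ up to $x_i$ lies in $D_i$, so it is anticomplete to $C$ and to the interior of $P_j$ for $j\ne i$. In particular, $y_i$ is not in the interior of $P_j$. Since $P_i$ is shortest, it is induced, and no vertex from $y_i$ onward has a neighbor in $A$. Therefore $A'$, $B'$, $\{x_1,\dots,x_k\}$ and $\{y_1,\dots,y_k\}$ form a spiny $k$-creature.
\end{proof}

\begin{lemma}\label{lem:touch}
Let $G\in\G_k$, and let $H$ be a graph whose vertices $v$ are assigned connected sets $F_v\subseteq V(G)$, so that distinct vertices $u,v$ are adjacent exactly when $F_u$ touches $F_v$. Then $H\in\G_k$.
\end{lemma}

\begin{proof}
If $(A,B,X,Y)$ is a spiny $k$-creature in $H$, apply Lemma \ref{lem:core} to the sets $\bigcup_{a\in A}F_a$, $\bigcup_{b\in B}F_b$, $D_i=F_{x_i}$ and $E_i=F_{y_i}$.
\end{proof}

\begin{lemma}\label{lem:few}
Let $G\in\G_k$, and let $A$ and $C$ be anticomplete connected sets. Let $\D$ be a family of pairwise anticomplete connected sets, each touching $A$ and anticomplete to $C$. Then there is $\D'\subseteq\D$ with $|\D'|<k$ such that every vertex of $N(C)\setminus N(A)$ with a neighbor in a member of $\D$ has a neighbor in a member of $\D'$.
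\end{lemma}

\begin{proof}
Let $\D'$ be minimal with the last property, and suppose it has $k$ distinct members $D_1,\dots,D_k$. For each $i$, some $s_i\in N(C)\setminus N(A)$ has a neighbor in $D_i$ and in no other member of $\D'$. Lemma \ref{lem:core} with $E_i=\{s_i\}$ gives a contradiction.
\end{proof}

A \emph{basic separator} of a graph $H$ is a set $N(C)$, where $C$ is a component of $H\setminus N[v]$ for some vertex $v$. A set is \emph{$t$-covered} if it is contained in the union of at most $t$ basic separators. If $B$ is connected and anticomplete to $v$, then $N(B)\cap N(v)$ is $1$-covered, as witnessed by the component of $H\setminus N[v]$ that contains $B$. The next lemma holds in all graphs, and it is what allows us to keep prisms.

\begin{lemma}\label{lem:clique}
Let $A$ and $B$ be anticomplete connected sets in a graph $H$. Then every clique $U\subseteq N(A)\cap N(B)$ is $2$-covered.
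\end{lemma}

\begin{proof}
Let $B'$ be a minimal connected subset of $B$ with $U\subseteq N(B')$. Choose $b\in B'$ so that $B''=B'\setminus\{b\}$ is connected or empty. The set $U\cap N(b)\subseteq N(A)\cap N(b)$ is $1$-covered, so we may assume that $B''\ne\emptyset$. By minimality, some $x\in U$ has no neighbor in $B''$. Since $U$ is a clique, $U\setminus N(b)\subseteq N(B'')\cap N(x)$, and this set is $1$-covered as well.
\end{proof}

\section{Structure of separators avoiding an independent set}\label{sec:structure}

Throughout this section, $G\in\G_k$ is connected and $k\ge2$. Let $\C$ be the family of all components of the graphs $G\setminus N[Q]$ with $1\le|Q|\le k$, so that $|\C|\le n^{k+1}$. We use the characterization from \cite{BT1} as a definition: a set $\Omega$ is a \emph{potential maximal clique} if
\begin{itemize}
\itemsep0em
\item[(P1)] $G\setminus\Omega$ has no full component, and
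\item[(P2)] every two non-adjacent vertices of $\Omega$ lie in $N(D)$ for some component $D$ of $G\setminus\Omega$.
\end{itemize}

\begin{lemma}\label{lem:recovery}
One can construct in time $n^{\Oh(k^2)}$ a family $\Pi$ that contains every potential maximal clique $\Omega$ of $G$ such that all components of $G\setminus\Omega$ belong to $\C$.
\end{lemma}

\begin{proof}
Let $V(G)=\{v_1,\dots,v_n\}$, let $G_i=G[\{v_1,\dots,v_i\}]$, and let $\Omega_i=\Omega\cap V(G_i)$. Let $\C_i$ be the family of all components of the sets $C\cap V(G_i)$ with $C\in\C$. Every component of $G_i\setminus\Omega_i$ belongs to $\C_i$. Let $i\ge0$ be minimum such that $\Omega_j$ is a potential maximal clique of $G_j$ for all $j\ge i$.

\claim{(1) $\Omega$ can be computed from $i$ and $\Omega_i$.}

If $v\notin Z$ and $Z\cup\{v\}$ satisfies (P2) in some graph, then after deleting $Z$ the component containing $v$ is full. So $Z$ and $Z\cup\{v\}$ are not both potential maximal cliques. Hence, for $j>i$, we have $v_j\in\Omega$ if and only if $\Omega_{j-1}\cup\{v_j\}$ is a potential maximal clique of $G_j$. This proves (1).

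\medskip

It suffices to list $n^{\Oh(k^2)}$ candidates for $\Omega_i$. If $i=0$, then $\Omega_i=\emptyset$. Otherwise $\Omega_{i-1}$ violates (P1) or (P2) in $G_{i-1}$. If it violates (P1), then $\Omega_{i-1}=N(D)\cap V(G_{i-1})$ for some $D\in\C_{i-1}$, and $\Omega_i$ is this set with or without $v_i$.

So assume that two non-adjacent vertices $u,u'\in\Omega_{i-1}$ violate (P2) in $G_{i-1}$. From now on, neighborhoods are taken in $G_i$. A component of $G_i\setminus\Omega_i$ that has both $u$ and $u'$ as neighbors must contain $v_i$, so there is exactly one such component, say $D_0$. Let $\D$ and $\D'$ be the families of the other components that have $u$ and $u'$, respectively, as a neighbor. The sets $\{u\}\cup\bigcup\D$ and $\{u'\}\cup\bigcup\D'$ are connected and anticomplete. By (P2), every vertex of $T=\Omega_i\setminus N(D_0)$ has a neighbor in both.

Apply Lemma \ref{lem:few} to $A=\{u\}$, $C=\{u'\}\cup\bigcup\D'$ and $\D$. It shows that $T\setminus N(u)$ is covered by the neighborhoods of fewer than $k$ members of $\D$. Similarly, $T\setminus N(u')$ is covered by the neighborhoods of fewer than $k$ members of $\D'$. Finally, every common neighbor of $u$ and $u'$ lies in $\Omega_i\cup D_0$. Therefore
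\[
\Omega_i=\bigl((N(u)\cap N(u'))\setminus D_0\bigr)\cup N(D_0)\cup N(D_1)\cup\dots\cup N(D_m)
\]
for some $D_0,\dots,D_m\in\C_i$ with $m\le2k-2$. There are $n^{\Oh(k^2)}$ sets of this form.
\end{proof}

Let $\X$ consist of the members of $\Pi$, the sets $N(v)$ for $v\in V(G)$, and all unions of at most $3k+1$ sets $N(C)$ with $C\in\C$. This family can be constructed in time $n^{\Oh(k^2)}$.

Now fix an independent set $J$, and call a set \emph{$J$-free} if it is disjoint from $J$. Let $H$ be obtained from $G$ by making $N(y)$ a clique for every $y\in J$. The algorithm does not know $H$, but the next lemma shows that it knows the relevant separators of $H$.

\begin{lemma}\label{lem:H}
The following hold.
\begin{enumerate}[(i)]
\itemsep0em
\item $H\in\G_k$.
\item If $X$ is $J$-free, then $G\setminus X$ and $H\setminus X$ have the same components, and each of them has the same neighborhood in $G$ as in $H$.
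\item If $C$ is a component of $H\setminus N_H[v]$, then $C\in\C$, and $N_H(C)=N_G(C)$ is $J$-free.
\item If $\Omega$ is a $J$-free clique of $H$ and $H\setminus\Omega$ has no full component, then $\Omega\in\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_v=\{v\}\cup(N_G(v)\cap J)$. Distinct vertices $u,v$ are adjacent in $H$ exactly when $F_u$ touches $F_v$ in $G$, and $N_H[v]=N_G[F_v]$. So (i) follows from Lemma \ref{lem:touch}. The ends of an edge in $E(H)\setminus E(G)$ have a common neighbor in $J$, which is not in $X$, and (ii) follows.

For (iii), every vertex of $N_H(C)$ has two neighbors that are non-adjacent in $H$, namely $v$ and a vertex of $C$. So $N_H(C)$ is $J$-free. By (ii), $C$ is connected in $G$ and $N_G(C)=N_H(C)\subseteq N_G(F_v)$. Apply Lemma \ref{lem:few} in $G$ to $\{v\}$, $C$, and the single vertices of $F_v\setminus\{v\}$. We obtain $Q\subseteq F_v$ with $v\in Q$, $|Q|\le k$ and $N_G(C)\subseteq N_G(Q)$. Thus $C$ is a component of $G\setminus N_G[Q]$.

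For (iv), $\Omega$ satisfies (P1) in $G$ by (ii). It satisfies (P2) because two of its vertices that are non-adjacent in $G$ have a common neighbor in $J$. Let $D$ be a component of $H\setminus\Omega$, and let $x\in\Omega\setminus N(D)$. Then $D$ is a component of $H\setminus N_H[x]$, so $D\in\C$ by (iii). Lemma \ref{lem:recovery} now gives $\Omega\in\Pi$.
\end{proof}

The main result of this section says that the $J$-free members of $\X$ suffice to decompose $G$ completely. The family $\PP$ should be thought of as the sets on which the solution is already known.

\begin{theorem}\label{thm:structure}
Let $\PP$ be a family of subsets of $V(G)$ such that:
\begin{itemize}
\itemsep0em
\item[(S1)] $\PP$ is closed under taking subsets;
\item[(S2)] $\{y\}\in\PP$ for every $y\in J$;
\item[(S3)] if $B$ is connected, $X,X'\in\X$ are $J$-free, $N(B)\subseteq X$, and every component of $B\setminus X'$ is in $\PP$, then $B\in\PP$.
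\end{itemize}
Then $V(G)\in\PP$.
\end{theorem}

\begin{proof}
All graph notions in this proof refer to $H$. By Lemma \ref{lem:H}(ii), condition (S3) remains true in $H$. By Lemma \ref{lem:H}(iii), every union of at most $3k+1$ basic separators is a $J$-free member of $\X$. Call the members of $\PP$ \emph{solved}. A vertex $v$ is \emph{sticky} for a set $B$ if every component of $B\setminus N[v]$ is solved.

\claim{(1) If $B$ is connected and unsolved, and $N(B)$ is $(3k+1)$-covered, then the vertices that are sticky for $B$ form a clique.}

Suppose that $u$ and $u'$ are sticky and non-adjacent. Let $C$ be the component of $H\setminus N[u]$ containing $u'$. A component of $B\setminus N(C)$ is either contained in $C$, in which case it avoids $N[u]$, or anticomplete to $C$, in which case it avoids $N[u']$. In both cases it is solved by (S1). Then $B$ is solved by (S3) with $X'=N(C)$, a contradiction. This proves (1).

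\medskip

A set $W\subseteq N(B)$ is \emph{anchored} for $B$ if it is empty, or if it is $(k+1)$-covered and $W\subseteq N(A)$ for some connected set $A$ anticomplete to $B$.

\claim{(2) If $B$ is connected and unsolved, and $N(B)$ is the union of two sets anchored for $B$, then $B$ contains an unsolved connected set whose neighborhood is a clique.}

We may assume that no proper subset of $B$ satisfies the hypothesis. Let $N(B)=W_1\cup W_2$ with $W_1,W_2$ anchored. By (1), it is enough to show that every vertex of $N(B)$ is sticky for $B$. Suppose that some vertex of $W_1$ is not, and let $A$ be a connected set anticomplete to $B$ with $W_1\subseteq N(A)$.

Choose an independent set $Z\subseteq W_1$ and an unsolved component $B'$ of $B\setminus N[Z]$, with $|B'|$ minimum. Then $B'\ne B$. Every vertex of $N(B')\cap B$ has a neighbor in $Z$ and none in $A$. By Lemma \ref{lem:few}, applied in $H$ to $A$, $B'$ and the single vertices of $Z$, we may replace $Z$ by a subset of size less than $k$ without changing $B'$. Now $N(B')\cap N(Z)$ is $(k-1)$-covered. Since $N(B')\subseteq W_1\cup W_2\cup N(Z)$, the set $N(B')$ is $(3k+1)$-covered.

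Let $U=(W_1\cap N(B'))\setminus N(Z)$. If $x\in U$, then $Z\cup\{x\}$ is independent, and every component of $B'\setminus N[x]$ is a component of $B\setminus N[Z\cup\{x\}]$ smaller than $B'$. So $x$ is sticky for $B'$. By (1), $U$ is a clique, and by Lemma \ref{lem:clique} applied to $A$ and $B'$, it is $2$-covered. Hence $W_1'=U\cup(N(B')\cap N(Z))$ is $(k+1)$-covered. Moreover, $W_1'\subseteq N(A\cup Z)$, and $A\cup Z$ is connected and anticomplete to $B'$. Thus $N(B')$ is the union of the anchored sets $W_1'$ and $W_2\cap N(B')$, contrary to the minimality of $B$. This proves (2).

\medskip

A \emph{lobe} is a connected set $B$ such that $N(B)$ is a clique, and either $N(B)=\emptyset$ or $N(B)\subseteq N(A)$ for some connected set $A$ anticomplete to $B$. Suppose that the lobe $V(G)$ is unsolved. Let $B$ be a minimal unsolved lobe, and let $S=N(B)$. By Lemma \ref{lem:clique}, $S$ is $2$-covered. Let $M$ be a maximal set such that $S\subseteq M\subseteq S\cup B$ and $H[M]$ has no clique cutset; it exists because $S$ is a clique.

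\claim{(3) Every component $D$ of $B\setminus M$ is solved and satisfies $N(D)\ne M$. In particular, $M\ne S$.}

Note that $N(D)\subseteq M$. Suppose that $u,v\in N(D)$ are non-adjacent, and let $P$ be an induced path from $u$ to $v$ with interior in $D$. For every clique $K$, the set $M\setminus K$ is connected, and every component of $P\setminus K$ contains $u$ or $v$. So $M\cup P$ has no clique cutset, contrary to the choice of $M$. Hence $N(D)$ is a clique.

Suppose that $N(D)=M$, and let $D'$ be a minimal connected subset of $D$ with $M\subseteq N(D')$. By the choice of $M$, the set $M\cup D'$ has a clique cutset $K$. Since $M$ is a clique, some component $E$ of $(M\cup D')\setminus K$ lies in $D'$. We have $E\ne D'$, for otherwise $M\subseteq K$ and $E$ is the only component. So there is a vertex $d\in D'\cap K$. All neighbors of $E$ in $M\cup D'$ lie in the clique $K$. Hence $D'\setminus E$ is connected, and every vertex of $M$ with a neighbor in $E$ is adjacent to $d$. This contradicts the minimality of $D'$. Therefore $N(D)\ne M$. It follows that $M\ne S$, since otherwise we could take $D=B$; and so $D\neq B$.

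Since $M$ has no clique cutset, $M\setminus N(D)$ is connected. Every $x\in N(D)$ has a neighbor in $M\setminus N(D)$, since otherwise $N(D)\setminus\{x\}$ is a clique cutset of $M$. Thus $D$ is a lobe, and it is solved by the minimality of $B$. This proves (3).

\claim{(4) $M$ is not a clique.}

Suppose it is. First assume that $M$ contains a vertex $y\in J$. Then $y\in B$, because $S$ is $J$-free. Since $N[y]$ is a clique and $M\subseteq N[y]\subseteq S\cup B$, we have $M=N[y]$. The components of $B\setminus N(y)$ are $\{y\}$ and those of $B\setminus M$. By (S2), (3) and (S3) with $X'=N(y)$, the set $B$ is solved, a contradiction.

So $M$ is $J$-free. A component of $H\setminus M$ either lies in $B$ or has its neighborhood in $S$, so by (3) none is full. By Lemma \ref{lem:H}(iv), $M\in\X$. Now (3) and (S3) with $X'=M$ show that $B$ is solved, a contradiction. This proves (4).

\medskip

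By (1) and (4), some $u\in M$ is not sticky for $B$. Let $B_1$ be an unsolved component of $B\setminus N[u]$. Its neighborhood is the union of $S\cap N(B_1)$ and $N(u)\cap N(B_1)$, and both sets are anchored for $B_1$. By (2), $B_1$ contains an unsolved connected set $B_2$ such that $N(B_2)$ is a clique. Since $M$ has no clique cutset, $M\setminus N(B_2)$ is connected. It contains $u$, which is not in $B_2$, so it is disjoint from $B_2$. Hence $B_2$ lies in a component of $B\setminus M$. By (3) and (S1), $B_2$ is solved, a contradiction.
\end{proof}

\section{Constructing a maximum weight independent set}\label{sec:algorithm}

Theorem \ref{thm:structure} does not provide a tree decomposition, because in claim (1) a subproblem is solved by restricting the solutions of other subproblems that may be larger. We therefore improve a table of solutions repeatedly, instead of filling it in a fixed order.

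\begin{proof}[Proof of Theorem \ref{thm:mwis}]
We may assume that $G$ is connected, with vertices $v_1,\dots,v_n$ and nonnegative integer weights $w$. After replacing $w(v_i)$ by $2^nw(v_i)+2^{i-1}$, distinct sets have distinct weights, and an optimal solution for the new weights is optimal for the old ones. Let $J$ be the heaviest independent set. If $X$ is $J$-free and $C$ is a component of $G\setminus X$, then $J\cap C$ is the heaviest independent subset of $C$.

We construct $\X$. For each $X\in\X$ we keep an independent set $I(X)\subseteq V(G)\setminus X$, which initially consists of one vertex from each component of $G\setminus X$. A \emph{round} has two steps.
\begin{itemize}
\itemsep0em
\item For all $X,X'\in\X$ and every component $C$ of $G\setminus(X\cup X')$, select the heaviest of the sets $I(X'')\cap C$ with $X''\in\X$. Let $I(X,X')$ be the union of the selected sets; it is independent.
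\item For every $X\in\X$ and every component $D$ of $G\setminus X$, replace $I(X)\cap D$ by the heaviest among itself and the sets $I(X,X')\cap D$ with $X'\in\X$.
\end{itemize}
We perform $n|\X|+1$ rounds and output the heaviest set $I(X)$. This takes time $n^{\Oh(k^2)}$.

Call a pair $(X,D)$ \emph{correct} if $X\in\X$ is $J$-free, $D$ is a component of $G\setminus X$, and $I(X)\cap D=J\cap D$. A correct pair stays correct, and there are at most $n|\X|$ pairs. So there is a round in which no new pair becomes correct. Consider the table at the start of that round, and let $\PP$ be the family of all sets $W$ such that $I(X)\cap W=J\cap W$ for some $X\in\X$.

Condition (S1) is clear. Condition (S2) holds because $\{y\}$ is a component of $G\setminus N(y)$, so $y\in I(N(y))$ at all times. Let $B$, $X$ and $X'$ be as in (S3), and let $D$ be a component of $G\setminus X$ that meets $B$. Then $D\subseteq B$, since $N(B)\subseteq X$. Every component $C$ of $D\setminus X'$ lies in a component of $B\setminus X'$, so $C\in\PP$, and the set selected for $C$ in the first step is $J\cap C$. Hence $I(X,X')\cap D=J\cap D$, and $(X,D)$ is correct after the round. By the choice of the round, it was already correct at the start. As this holds for every such $D$, we have $I(X)\cap B=J\cap B$, and so $B\in\PP$. Thus (S3) holds.

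By Theorem \ref{thm:structure}, $V(G)\in\PP$. So $I(X)=J$ for some $X\in\X$. The weight of $I(X)$ never decreases, and therefore the algorithm outputs $J$.
\end{proof}

\end{document}
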